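\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{problem}{Problem}
\newcommand\A{\mathcal A}
\newcommand\Sk{\mathcal S}
\newcommand\N{\mathcal N}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\J{\mathbf J}
\newcommand\head[1]{\par\bigskip\noindent\textbf{#1}\par\nopagebreak\medskip}
\title{\large\bf INVARIANTS OF CONWAY TYPE FOR LINKS IN 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Our aim is to find all compact oriented 3-manifolds in which the main theorem of Przytycki and Traczyk [PT] is true. Links are oriented. As usual, $L_+,L_-,L_0$ denote links which agree outside a ball, and which inside it show a positive crossing, a negative crossing and the smoothing. By a Conway algebra we mean a set $\A$ with two operations such that
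\begin{gather}
(a|b)|(c|d)=(a|c)|(b|d),\tag{1.1}\\
(a|b)*b=a=(a*b)|b.\tag{1.2}
\end{gather}
The other transposition axioms of [PT] follow from these [P2], and we will supply the constants separately. Theorem 1.8 of [PT] says that any elements $a_n$ with $a_n|a_{n+1}=a_n$ are the values, on the trivial links in $S^3$, of exactly one invariant satisfying the Conway relations below.

Let $M$ be a compact connected oriented 3-manifold. Filling a boundary sphere with a ball has no effect on links, so we assume that $\partial M$ contains no sphere. The homotopy class of a non-empty link is a finite multiset $\mu$ of conjugacy classes of $\pi_1M$. We write $\mu^+$ for $\mu$ with one more trivial class. The letter $\alpha$ is reserved for multisets, possibly empty, of non-trivial classes.

\begin{definition}\textbf{1.3.} $M$ has the \emph{Conway property} if one can choose a link $T_\mu$ in every class $\mu$ so that the following holds. For every Conway algebra $\A$ and all $a_\mu\in\A$ with $a_\mu|a_{\mu^+}=a_\mu$ there is a unique $\A$-valued isotopy invariant $w$ of non-empty links in $M$ with
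\[w_{T_\mu}=a_\mu,\qquad w_{L_+}=w_{L_-}|w_{L_0},\qquad w_{L_-}=w_{L_+}*w_{L_0}.\]
\end{definition}

We also need the linear version. Put $R=\Z[h,\delta,u^{-1}]$, where $u=1-h\delta$. The skein module $\Sk(M)$ is the $R$-module generated by the isotopy classes of links, the empty one included, with the relations
\begin{equation}
L_+=uL_-+hL_0,\qquad L\sqcup O=\delta L.\tag{1.4}
\end{equation}
Here $O$ is a trivial circle in a separate ball. We call $M$ \emph{atoroidal} if every subgroup $\Z^2$ of $\pi_1M$ is conjugate into the group of a boundary torus. Our result is the following.

\begin{theorem}\textbf{1.5.} The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $M$ is irreducible and atoroidal;
\item[(b)] $M$ has the Conway property;
\item[(c)] $\Sk(M)$ is free, with a basis consisting of one link $T_\alpha$ in each class $\alpha$;
\item[(d)] $\Sk(M)$ is torsion free.
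\end{enumerate}
In particular, a closed manifold has the Conway property if and only if it is hyperbolic or spherical.
\end{theorem}

In \S2 we deduce (c) and (b) from (a). In \S3 we show that (b) and (d) fail when (a) does. Clearly (c) implies (d).

Freeness was known for thickened surfaces [HK, T, P1] and for lens spaces [C, GM, K]. For manifolds as in (a), linear independence results are due to Kalfagianni and Lin [KL] and to Kaiser [K]. The main new point is that the $T_\alpha$ \emph{generate}. This was asked by Kalfagianni (see [C, Question 1]), and it is recorded in [K, \S1] as a conjecture for hyperbolic manifolds. Our proof uses no diagrams. The length of a link takes the place of its crossing number, and $T_\alpha$ is a cable of a family of closed geodesics.

\begin{example}\textbf{1.6.} Substitute $u=v^2$, $h=vz$, $\delta=(v^{-1}-v)/z$. Then $\Sk(M)$ becomes the usual HOMFLYPT skein module over $\Z[v^{\pm1},z^{\pm1}]$. Under (a) it is therefore free on the monomials in the non-trivial conjugacy classes. This proves Przytycki's conjecture [P3, Conjecture IX.4.6] for hyperbolic and spherical manifolds, without its assumptions on homology and on incompressible surfaces.
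\end{example}

\begin{example}\textbf{1.7.} The Poincar\'e sphere and the exterior of the figure eight knot have the Conway property. The Brieskorn sphere $\Sigma(2,3,7)$ and the exterior of the trefoil do not.
\end{example}

\section{Proof of the Main Theorem}

In this section we assume (a). By the geometrization theorems of Thurston and Perelman (see [AFW, Kap]), the interior of $M$ has a complete metric of constant curvature $\kappa$, of one of three kinds:
\begin{itemize}
\item $\kappa=1$, and $M$ is closed;
\item $\kappa=0$, and the interior is $T^2\times\R$ or its quotient, the orientable line bundle over the Klein bottle;
\item $\kappa=-1$, the metric is geometrically finite, and all cusps have rank two.
\end{itemize}
In the last case the points of injectivity radius at most a given number lie in the union of a compact set and the cusp neighbourhoods. We work in the interior and denote the group of deck transformations by $\Gamma$.

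\head{Straight Tangles}

Let $B\subset\R^3$ be a round ball with distinct points $x_1,\dots,x_n,y_1,\dots,y_n$ on its boundary. For use in the Appendix we also allow $B$ to be a solid cylinder, with the $x_i$ in its bottom and the $y_i$ in its top. A tangle consists of closed curves and of $n$ arcs going from the $x$'s to the $y$'s. Tangles and relations 1.4 define a module $\Sk(B)$. We use the classical fact that it is free of rank $n!$, with the descending tangles without closed curves as a basis. (They generate by the resolving tree procedure of [PT]. They are independent already over $\Z[v^{\pm1},z^{\pm1}]\supset R$ by [MT].)

Call the end points \emph{generic} if no four points $x_i,x_j,y_k,y_l$ are coplanar. Then for each permutation $\sigma$ the chords $[x_i,y_{\sigma(i)}]$ form a tangle $\Delta_\sigma$. A metric ball in $\mathbb H^3$, or a small one in $S^3$, is a round ball in the projective model. So the next lemma applies in all three geometries, with length measured in the given metric.

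\begin{lemma}\textbf{2.1.} For generic end points the $\Delta_\sigma$ form a basis of $\Sk(B)$ over $R$. If $\Delta_\sigma$ occurs in the expansion of a piecewise smooth tangle $X$, then
\begin{enumerate}
\item[(i)] $\#(\Delta_\sigma\cap P)\le\#(X\cap P)$ for every plane $P$ which is transverse to $X$ and misses the end points;
\item[(ii)] $\operatorname{length}\Delta_\sigma\le\operatorname{length}X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $P$ and $m$. Let $U\subset\Sk(B)$ be generated by the tangles which meet $P$ transversally in at most $m$ points, and let $U'\subset U$ be generated by the $\Delta_\sigma$ among them. Let $X$ be such a tangle. Suppose that an arc of $X\setminus P$ has both ends on $P$. Crossing changes away from $P$ make it unknotted and unlinked from the rest of its half of $B$, and then we push it through $P$. When no such arc remains, every arc of $X$ meets $P$ at most once and the closed curves miss $P$. Now an isotopy preserving $P$ and crossing changes away from $P$ turn $X$ into some $\Delta_\sigma$ together with trivial circles. All the smoothings met on the way belong to $U$. Hence $U=U'+hU$.

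Since $R$ is Noetherian, $U$ is finitely generated. Nakayama's lemma gives $f\equiv1\pmod h$ with $fU\subset U'$, and $f\ne0$ because $R/(h)=\Z[\delta]$. Taking $P$ disjoint from $B$, we see that the $n!$ tangles $\Delta_\sigma$ generate over the field of fractions of $R$, so they are a basis over this field. Taking $P$ arbitrary, we get (i) for the expansion over this field. By Crofton's formula, length is the integral of $\#(\,\cdot\,\cap P)$ over the space of planes, so (ii) follows.

It remains to show that the $\Delta_\sigma$ are a basis over $R$. This is so for one position of the end points. Indeed, put them in general position in a plane which bisects $B$, move $x_i$ along $\partial B$ to the height $\varepsilon^i$ above this plane, and perturb by a much smaller amount. For small $\varepsilon$ all the $\Delta_\sigma$ are then descending.

Join this position to the given one by a path along which genericity fails at finitely many moments, each time for one quadruple only. Identify the modules along the path by an ambient isotopy. At such a moment each $\Delta_\sigma$ either keeps its isotopy class or undergoes one crossing change. In the second case the smoothing is, after rounding its two corners, strictly shorter than the singular tangle $\Delta_\sigma$. By (ii), just before this moment its expansion involves only those $\Delta_\tau$ which at the moment itself are strictly shorter than $\Delta_\sigma$. The transition matrix is thus triangular, with diagonal entries $1$ or $u^{\pm1}$. So a basis over $R$ remains a basis.
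\end{proof}

Expanding a link by Lemma 2.1, after a slight perturbation which makes the end points generic, will be called \emph{straightening} it in $B$.

\head{Systems of Geodesics}

Let $F_\ell\subset\Sk(M)$ be generated by the links of length less than $\ell$.

\begin{definition}\textbf{2.2.} A \emph{system} consists of distinct primitive oriented closed geodesics $\gamma_1,\dots,\gamma_r$ ($r\ge0$) and, for each $i$, an isotopy class of closed braids with $k_i\ge1$ strands in the normal bundle of $\gamma_i$. Its \emph{length} is $\sum k_i\lambda_i$, where $\lambda_i$ is the length of $\gamma_i$. An \emph{$\varepsilon$-realization} is a link which is the image, under the exponential map, of braids in the given classes with $C^1$-norm less than $\varepsilon$.
\end{definition}

The geodesics may cross themselves and each other, and one of them may be the reverse of another. So realizations need not be isotopic.

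\begin{lemma}\textbf{2.3.} For a system of length $\ell$ there is $\varepsilon>0$, depending only on the $\gamma_i$ and $k_i$, such that any two $\varepsilon$-realizations are equal in $\Sk(M)/F_\ell$ up to a power of $u$.
\end{lemma}

\begin{proof}
Using contraction of the fibres, join the two families of braids by a generic isotopy of braids of norm less than $\varepsilon$. Its image in $M$ is a homotopy with finitely many crossing changes. It suffices to show that for small $\varepsilon$ their smoothings lie in $F_\ell$.

Suppose this fails for a sequence $\varepsilon\to0$. We may assume that the double points converge to $p$ and that the two directions at them converge to unit vectors $e,e'$. Then $e\ne e'$. Otherwise both preimages of the double point would tend to the same point of the zero section of the same normal bundle, and the exponential map is injective near that point.

Take a small ball $B$ centred at $p$ which the geodesics meet in diameters only, $n$ of them if counted with multiplicities $k_i$. Take a plane $P$ through $p$ which is transverse to the diameters and is crossed by $e$ and $e'$ in opposite directions. Move $P$ slightly so that it contains the double point. For small $\varepsilon$ each of the $n$ strands crosses $P$ once, so the smoothing can be drawn to meet $P$ in $n-2$ points. Straighten it in $B$. By 2.1(i), every term has a chord with both ends on one side of $P$. The end points converge to points off the limit plane, so this chord is shorter than a diameter by a fixed amount. The length outside $B$ tends to $\ell-n\operatorname{diam}B$. Hence all terms are eventually shorter than $\ell$, a contradiction.
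\end{proof}

We call such realizations \emph{small}. Their common value in $\Sk(M)/F_\ell$, up to powers of $u$, is the \emph{value} of the system. Two systems of the same length with a common small realization have the same value. In particular the value is locally constant, hence constant, along a continuous family of systems of fixed length.

\head{Standard Links}

Let $W=\R/\Z\times\mathbb C$. A component with $J$ strands of a closed braid in $W$ is a function $\xi:\R/J\Z\to\mathbb C$. For $\theta\in\R$ put
\[E=\sum\int_0^J|\xi'-2\pi i\theta\xi|^2\,dt,\qquad N=\sum\int_0^J|\xi|^2\,dt,\]
where the sums run over the components. Write $e_s(t)=e^{2\pi ist}$.

Suppose $\theta$ is irrational. Let $s_J$ and $s_J'$ be the nearest and the second nearest points of $\frac1J\Z$ to $\theta$, and put
\[\omega_J=2\pi|s_J-\theta|,\qquad K_J=e_{s_J}+\varepsilon e_{s'_J}\quad(\varepsilon>0\text{ small}).\]
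If $s_J$ has denominator $j$, then $K_J$ is the $(J/j,\pm1)$ cable of the torus knot $e_{s_J}$. Order the parts of a partition $\J=(J_1,\dots,J_q)$ so that $\omega_{J_1}\le\dots\le\omega_{J_q}$, and put
\[K_\J=c_1K_{J_1}\cup\dots\cup c_qK_{J_q},\qquad c_1>\dots>c_q>0.\]
Parts with equal $\omega_J$ have equal $s_J$, and their order does not affect the isotopy class. If $\theta$ is rational, we choose $s_J$, $s'_J$ and the order as for an irrational number slightly greater than $\theta$, but compute $\omega_J$ with $\theta$ itself.

\begin{lemma}\textbf{2.4.} For every $\theta$, each closed braid with $k$ strands is, in $\Sk(W)$, an $R$-linear combination of the $K_\J$, where $\J$ runs over the partitions of $k$.
\end{lemma}

The proof is given in the Appendix.

Let $\gamma$ be a primitive oriented closed geodesic of length $\lambda$. The corresponding element $g_\gamma\in\Gamma$ moves a lift of $\gamma$ forward by $\lambda$ and turns its oriented normal plane by some angle $-2\pi\theta$. Identify the normal bundle of $\gamma$ with $W$ so that $\zeta=e^{-2\pi i\theta t}\xi$ is the coordinate in a parallel frame. By the second variation formula, a braid with $k$ strands, multiplied by a small $c$, has in $M$ the length
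\begin{equation}
k\lambda+\frac{c^2}{2\lambda}\,(E-\kappa\lambda^2N)+o(c^2).\tag{2.5}
\end{equation}
We call $J$ \emph{stable}, \emph{neutral} or \emph{unstable} for $\gamma$ according as $\omega_J^2-\kappa\lambda^2$ is positive, zero or negative. Note that $g_\gamma^J$ turns the normal plane by the angle $J\omega_J\in[0,\pi]$.

If $s$ is rational and $4\pi^2(s-\theta)^2=\kappa\lambda^2$, then for small $c>0$ the curve $ce_s$ is a closed geodesic of speed $\lambda$. Indeed, for $\kappa=0$ it has constant $\zeta$, and for $\kappa=1$ it lifts to the great circle $(e^{i\lambda t}\cos c,\,e^{\pm i\lambda t}\sin c)$.

A non-trivial element of $\Gamma$ is a \emph{Clifford translation} if $\kappa=0$ and it is a translation, or if $\kappa=1$ and its two rotation angles in $[0,\pi]$ are equal.

\begin{definition}\textbf{2.6.} A system is \emph{reduced} if each of its geodesics $\gamma$ is of one of two types:
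\begin{enumerate}
\item[(I)] $\gamma$ carries a braid $K_\J$ all of whose parts are stable;
\item[(II)] $g_\gamma$ is a Clifford translation and $\gamma$ carries a single $K_J$. For $\kappa=1$ we require also that $J\lambda<\pi$, or that $J=1$ and $\lambda=\pi$.
\end{enumerate}
\end{definition}

\begin{lemma}\textbf{2.7.} If $\alpha$ contains no parabolic class, there is a reduced system with homotopy class $\alpha$. Any two such systems have the same length and the same value.
\end{lemma}

\begin{proof}
Let $g\ne1$ be neither parabolic nor a Clifford translation. It has a unique oriented axis of least displacement. So its conjugacy class is that of $g_\gamma^J$ for exactly one pair $(\gamma,J)$ with $J$ stable. (For $\kappa=0$, stability says that $g_\gamma^J$ is not a translation. For $\kappa=1$, it says that $J\lambda$ is the smaller of two unequal rotation angles.) Conversely, all stable pairs arise in this way. Thus $\alpha$ determines the geodesics of type (I) and their braids.

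Each Clifford translation $g$ in $\alpha$ needs its own geodesic $\gamma$ of type (II). Unless $\kappa=1$ and $g=-1$, the axes of $g$ are the orbits of a one-parameter group $H$. This is a group of translations, or $\{e^{tI}\}$ where $g=e^{\varphi I}$, $0<\varphi<\pi$, and $I$ is an orthogonal complex structure on $\R^4$. Condition (II) says that $\gamma$ lifts to an orbit whose stabilizer is exactly $H\cap\Gamma$. This determines $\lambda$ and $J$. The orbits form a plane or a 2-sphere, and those with a larger stabilizer form a closed discrete subset. For $\kappa=0$ they are axes of screw motions. For $\kappa=1$, an element of $\Gamma$ which preserves infinitely many orbits agrees on two of them with the same $e^{tI}$, and so equals it.

If $g=-1$, then $\gamma$ lifts to a great circle with stabilizer $\{\pm1\}$. Such circles form the complement of finitely many points and 2-spheres in the 4-manifold of oriented great circles.

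In every case the possible lifts of $\gamma$ form a connected manifold of dimension at least two, over which the braid $K_J$ varies continuously. The requirement that the geodesics be distinct removes only a subset of codimension at least two from the product of these manifolds. So the reduced systems of class $\alpha$ form a non-empty connected family of fixed length.
\end{proof}

We define the \emph{standard link} $T_\alpha$ to be a small realization of such a system. For $\kappa=0$ we put the geodesics of type (II) at different positive distances from the zero section, so that each of the corresponding components lies alone in a layer $T^2\times I$. If $\alpha$ contains parabolic classes, we realize them by standard links of $T^2\times\R$ placed far out in the cusps. Finally, $T_\mu$ is the appropriate $T_\alpha$ together with trivial circles.

\head{Standard Links Generate}

Let $V$ be the span of the standard links. If there are cusps we change this definition: $V$ is then the set of those $x\in\Sk(M)$ for which $x\cup Y$ lies in that span for every link $Y$, possibly empty, placed far out in the cusps. We treat $T^2\times\R$ first, so we may assume that this $V$ contains $T_\alpha$ whenever $\alpha$ has no parabolic class.

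Call a link \emph{bad} if it is not in $V$. Every expansion of a bad link has a bad term. Suppose that bad links exist, and let $\ell$ be the infimum of their lengths. Then $F_\ell\subset V$. Take a sequence of bad links whose lengths are less than $\ell+1$ and tend to $\ell$.

\medskip
\textsc{Step 1.} \emph{We may assume that the links lie in a fixed compact set.}

For $\kappa=0$, contract the $\R$-direction. Let $\kappa=-1$. In each cusp the link misses some horotorus of depth at most $\ell+1$. Delete the components beyond it; by the definition of $V$ the link stays bad. Enclose each remaining component in a metric ball of radius equal to its length. As long as two balls meet, replace them by one which contains both and whose radius is the sum of their radii. We get disjoint balls of radii less than $\ell+1$, with centres at bounded depth in the cusps. Those with centres outside a fixed compact set are therefore embedded. A sublink inside such a ball contributes only a scalar factor, so we may delete it.

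\medskip
\textsc{Step 2.} \emph{We may assume that the links are geodesic polygons with a bounded number of vertices.}

Approximate each link by a polygon. Cover a neighbourhood of the compact set by balls $B(p_j,r)$, $j=1,\dots,m$, with $r$ so small that Lemma 2.1 applies in $B(p_j,2r)$. For $j=1,\dots,m$ in turn, do the following. By the coarea formula, some sphere about $p_j$ of radius between $r$ and $2r$ meets the current polygon transversally in at most $(\ell+1)/r$ points. Make these points vertices, straighten inside the sphere, and keep a bad term. By 2.1(ii) the length grows only by the arbitrarily small amount caused by perturbing the new vertices. In the end all the original vertices have disappeared, and at most $m(\ell+1)/r$ have been created.

\medskip
\textsc{Step 3.} \emph{There is a system of length $\ell$ whose small realizations are bad.}

A subsequence converges, edge by edge, to a possibly singular and degenerate polygon of length $\ell$. About the points which are its vertices take small disjoint balls which it meets in radii only. A ball with $n$ incoming and $n$ outgoing radii, counted with multiplicity, contains the length of $n$ diameters. Straighten the links of the sequence in these balls, keep bad terms, and pass to a subsequence again. The new links have length at least $\ell$, so every chord converges to a diameter. Hence they converge, together with their tangent directions, to a union of closed geodesics of total length $\ell$. After rounding the corners they are eventually small realizations of systems. We call such a system bad.

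\medskip
\textsc{Step 4.} \emph{There is a bad reduced system of length $\ell$.}

The lengths of closed geodesics form a closed discrete set. So among the bad systems of length $\ell$ we may choose one with the greatest sum $\sum\lambda_i$. Realize it inside thin disjoint tubes about small perturbations of the $\gamma_i$, and apply Lemma 2.4 in each tube. Some term is bad. We may therefore assume that every geodesic $\gamma$ of the system carries a braid $K_\J$. Let $J=J_1$ be its outermost part.

If $J$ is stable, then so are all the parts, and $\gamma$ is of type (I).

Suppose $J$ is unstable. Then $E-\kappa\lambda^2N<0$ on $K_J$. Make all the other components much closer to their geodesics than this one. By 2.5 we get a small realization shorter than $\ell$, which is impossible.

Suppose $J$ is neutral, and let $j$ be the denominator of $s_J$. For small $c>0$ the curve $\gamma'=ce_{s_J}$ is a primitive closed geodesic of length $j\lambda$, different from all the $\gamma_i$. Regard $K_J$ as a braid about $\gamma'$ and leave the other parts on $\gamma$, omitting $\gamma$ if there are none. The new system has length $\ell$ and shares a small realization with the old one, so it is bad. By maximality, $j=1$ and $J$ is the only part. Thus $g_\gamma$ is a Clifford translation, and for $\kappa=1$ we have $J\lambda=J\omega_J\le\pi$.

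It remains to consider $\kappa=1$ and $J\lambda=\pi$. Then $|s_J'-\theta|=|s_J-\theta|$, so $ce_{s'_J}$ is a primitive closed geodesic of length $J\lambda$. Since $s_J$ is an integer, $K_J$ is isotopic to this braid by translations of the fibres. Maximality now gives $J=1$. So $\gamma$ is of type (II), and Step 4 is complete.

\medskip
By Lemma 2.7, a small realization of a reduced system of length $\ell$ equals some $u^nT_\alpha$ modulo $F_\ell$, and so it is not bad. This contradiction shows that the standard links generate $\Sk(M)$.

\head{Standard Links Are Independent}

Here we follow the method of [KL] and [K]. Fix $\alpha$ and put $R_n=\Q[\delta,h]/(h^n)$. We construct compatible $R$-linear maps $f_n:\Sk(M)\to R_n$ such that $f_n(T_\alpha)=1$ and $f_n(T_{\alpha'})=0$ for $\alpha'\ne\alpha$. This suffices, because $R$ embeds in $\Q[\delta][[h]]$.

Start with $f_0=0$ and suppose $f_n$ is given. To a crossing change from $L_-$ to $L_+$ attach the map
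\[a\mapsto ua+hf_n(L_0).\]
It takes the lifts of $f_n(L_-)$ to $R_{n+1}$ bijectively onto the lifts of $f_n(L_+)$, and commutes with translations by $h^n\Q[\delta]$. So we can transport lifts along generic paths in the space $\mathcal X$ of smooth maps of a union of numbered circles into $M$.

In a generic two-parameter family there are two kinds of exceptional points: maps with two double points, and maps where a kink shrinks to a point (compare [KL, Proposition 2.1.1]). Around a point of the first kind, the two orders of crossing changes both give
\[u^2a+uhf_n(L_{0-})+uhf_n(L_{-0})+h^2f_n(L_{00}).\]
Around a point of the second kind we get $ua+h\delta f_n(L)=a$. Hence transport around loops defines a homomorphism $\pi_1(\mathcal X,T_\mu)\to h^n\Q[\delta]$, which vanishes on isotopies.

Since $\pi_2M=0$, the group $\pi_1(\mathcal X,T_\mu)$ is the product of the centralizers of the components. In each factor the isotopies give a subgroup of finite index. A trivial circle can be carried along any loop. A component lying alone in a layer $T^2\times I$ can be translated in it. Every other centralizer is finite, or is infinite cyclic and contains the rotation of the parameter. As $h^n\Q[\delta]$ is torsion free, the homomorphism is zero.

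Define $f_{n+1}$ by transporting the prescribed values from the $T_\mu$. Renumbering homotopic components changes the result by a constant, and these constants form a homomorphism from a finite group to $h^n\Q[\delta]$. So they vanish as well. The first relation 1.4 holds by construction. The second holds because a generic homotopy of links misses some ball. This proves (c).

\head{Passing to Conway Algebras}

Let $\Lambda=\Z[u^{\pm1},h]$, so that $R=\Lambda[\delta]/(h\delta+u-1)$. We first attach a $\Lambda$-module to a Conway algebra $\A$.

By 1.2 the maps $\rho_b:a\mapsto a|b$ are permutations of $\A$. Axiom 1.1 says that $\rho_{c|d}\rho_b=\rho_{b|d}\rho_c$, that is,
\begin{equation}
\rho_{b|d}^{-1}\rho_{c|d}=\rho_c\rho_b^{-1}.\tag{2.8}
\end{equation}
Fix $e\in\A$ and put $\rho=\rho_e$ and $\phi(b)=\rho_b\rho^{-1}$. We have
\[\rho_d\rho^{-1}\rho_b=\rho_{e|e}^{-1}\rho_{d|e}\rho_b=\rho_{e|e}^{-1}\rho_{b|e}\rho_d=\rho_b\rho^{-1}\rho_d.\]
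So the $\phi(b)$ generate an abelian group $D$ of permutations, which we write additively. By 2.8, conjugation by $\rho$ takes $\phi(c)-\phi(b)$ to $\phi(c|d)-\phi(b|d)$. It is therefore an automorphism $u$ of $D$, and $\phi(\rho_dc)-u\phi(c)$ does not depend on $c$.

It follows that for $g\in D$ the element $h(g)=\phi(gc)-\phi(c)$ does not depend on $c$. The map $h$ is additive. It commutes with $u$, because
\[\phi(\rho g\rho^{-1}c)-\phi(c)=u\big(\phi(g\rho^{-1}c)-\phi(\rho^{-1}c)\big).\]
Thus $D$ is a $\Lambda$-module. With $d_0=\phi(e|e)$ we have, for $g\in D$ and $a,b\in\A$,
\begin{equation}
\phi(g\rho a)=u\phi(a)+hg+d_0,\qquad\phi(a|b)=u\phi(a)+h\phi(b)+d_0.\tag{2.9}
\end{equation}

Next, let $\Sk'$ be the $\Lambda$-module generated by the non-empty links with the first relation 1.4. Adding a trivial circle makes it an $R$-module, and $\Sk(M)=(\Sk'\oplus R\emptyset)/R(O-\delta\emptyset)$. So $\Sk'$ is a submodule of $\Sk(M)$ with quotient $R/(\delta)$. By (c) it is free over $R$ on $O$ and the non-empty $T_\alpha$. In other words, over $\Lambda$ it is presented by the generators $T_\mu$ and the relations $T_\mu=uT_\mu+hT_{\mu^+}$.

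\medskip
\emph{Uniqueness.} Let $w,w'$ be invariants with the same initial values. By 2.9, $\phi(w_L)-\phi(w'_L)$ defines a linear map $\Sk'\to D$. It vanishes on the $T_\mu$, so it is zero. Thus $\rho_{w_L}=\rho_{w'_L}$ for all $L$, and the equality $w_L=w'_L$ spreads from the $T_\mu$ to all links through crossing changes.

\medskip
\emph{Existence.} Let $\N$ be the $\Lambda$-module generated by the non-empty links and a symbol $k$, with the relations $L_+=uL_-+hL_0+k$. Then $\N/\Lambda k=\Sk'$. The linear map $\epsilon:\N\to\Lambda$ with $\epsilon(L)=1$ and $\epsilon(k)=1-u-h$ is injective on $\Lambda k$, and shows that $\Lambda k$ is free. By the five lemma, $\N$ is presented by the generators $T_\mu,k$ and the relations $T_\mu=uT_\mu+hT_{\mu^+}+k$. By 2.9 there is therefore a linear map $\psi:\N\to D$ with $\psi(T_\mu)=\phi(a_\mu)$ and $\psi(k)=d_0$.

To a crossing change from $L_-$ to $L_+$ attach the element $(L_0,1)$ of the group $\N\rtimes\Z$, where $1\in\Z$ acts as $u$. To the opposite change attach the inverse. This group acts on $\A$ by $(x,n)\mapsto\psi(x)\rho^n$. Define $w_L$ by applying to $a_\mu$ the product along a sequence of crossing changes from $T_\mu$ to $L$.

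We must show that the product along a closed sequence fixes $a_\mu$. Changing the crossing in a kink of $T_\mu$ acts as $\rho_{a_{\mu^+}}^{\pm1}$, which fixes $a_\mu$. So we may assume that the product has the form $(x,0)$. The group also acts on $\Sk'$, by $(x,n)y=u^ny+hx$, and there $(L_0,1)$ takes $L_-$ to $L_+$. Hence $hx=0$ in $\Sk'$. As $\Sk'$ is torsion free, $x\in\Lambda k$. Moreover $\epsilon(x)=0$, since $\epsilon$ sends all the elements $(L_0,1)$ to the same element of $\Lambda\rtimes\Z$. So $x=0$, and $w$ is well defined.

By 2.9 the equality $\phi(w_L)=\psi(L)$ spreads from the $T_\mu$ to all links. Therefore
\[w_{L_+}=\psi(L_0)\rho\,w_{L_-}=w_{L_-}|w_{L_0},\]
and the other Conway relation follows from 1.2. This proves (b).

\section{Spheres and tori}

Consider a link $L=\gamma\cup K$ of two components. Keep $K$ fixed and move $\gamma$ along a generic closed homotopy. Every passage of $\gamma$ through $K$ has a sign, and its smoothing is a knot. Let $\Omega$ be the signed sum of the free homotopy classes of these knots. It is a case of the string bracket of Chas and Sullivan [CS], whose role in skein relations is explained in [K].

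\begin{lemma}\textbf{3.1.} If $\Omega\ne0$ for some closed homotopy, then (b) and (d) fail.
\end{lemma}

\begin{proof}
Going around the homotopy we get $L=u^nL+h\sum\pm u^{n_i}L_0^i$, where the $L_0^i$ are all the smoothings. So $hx=0$ for
\[x=\sum\pm u^{n_i}L^i_0-\frac{1-u^n}{1-u}\,(L\sqcup O).\]
Putting $h=0$ and $u=1$ maps $\Sk(M)$ to the free abelian group on the homotopy classes of links. The one-component part of the image of $x$ is $\Omega$. Thus $x\neq0$ and (d) fails.

Let $\A$ be the free $R/(h^2)$-module on the classes $\alpha$, with $a|b=ua+hb$. Put $a_\mu=\delta^m\alpha$ if $\mu$ consists of $\alpha$ and $m$ trivial classes. These elements are independent over $\Z$ in $\A/h\A$. Whatever the links $T_\mu$ are, an invariant $w$ would satisfy $w_L\equiv a_\mu\pmod h$ for all $L$ of class $\mu$. Extending $w$ linearly we would get $hw_x=0$ and $w_x\notin h\A$, which is impossible.
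\end{proof}

\begin{proposition}\textbf{3.2.} If (a) fails, then $\Omega\ne0$ for some closed homotopy.
\end{proposition}

\begin{proof}
Note that $\gamma$ can sweep out an embedded sphere, if we pull a small arc of it over the sphere. It can sweep out an embedded torus in which it is an essential curve, if we translate it. We consider four cases, each time assuming that the earlier ones do not apply.

\medskip
\textsc{Case 1.} \emph{$M$ contains a non-separating sphere or torus.} Let $\gamma$ sweep it out once and let $K$ meet it once. Then $\Omega$ has a single term.

\medskip
\textsc{Case 2.} \emph{$M$ is reducible.} A sphere splits $\pi_1M$ as $G_1*G_2$, and both factors are non-trivial by the Poincar\'e conjecture. Take $1\ne a\in G_1$ and $1\ne b\in G_2$. Let $K$ represent $ab$ and meet the sphere twice, and let $\gamma$ represent $(ab)^{-1}$. Then
\[\pm\Omega=[\gamma ab]-[\gamma ba]=[1]-[b^{-1}a^{-1}ba]\ne0.\]

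\medskip
\textsc{Case 3.} \emph{$M$ is Seifert fibred.} Since $M$ is irreducible and not atoroidal, it has a finite regular cover $\widehat M$ which is a circle bundle over an oriented surface $F$ of positive genus. The covering group $G$ acts on $H_1(F)$; let $G_0$ be the kernel of this action. Choose $x,y\in H_1(F)$ with stabilizer $G_0$ and with $x\cdot y\ne0$. Replace $y$ by a large multiple. Then $g'(gx+y)=x+y$ forces first $g'\in G_0$ and then $g\in G_0$.

Let $\gamma$ and $K$ be the images in $M$ of loops in $\widehat M$ lying over $x$ and $y$. Rotate the first loop once along the fibres. The passages in $M$ correspond to passages of its translates by the elements $g\in G$ through the second loop, and the corresponding smoothings lift to loops lying over $gx+y$. Freely homotopic loops in $M$ give the same $G$-orbit in $H_1(F)$. Only the elements of $G_0$ contribute to the orbit of $x+y$. They preserve the orientation of $F$, hence also that of the fibres. So this orbit has coefficient $\pm|G_0|\,x\cdot y\ne0$.

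\medskip
\textsc{Case 4.} In the remaining case the torus decomposition of $M$ is non-trivial. One of its tori $T$ splits $\pi_1M$ as $G_1*_CG_2$, where $C=\pi_1T$ is a proper subgroup of both factors. Take $a\in G_1\setminus C$ and $b\in G_2\setminus C$. Let $K$ represent $(ab)^n$ and meet $T$ in $2n$ points, and let $1\ne\gamma\in C$. Then $\Omega$ is a non-zero multiple of $[\gamma(ab)^n]-[\gamma(ba)^n]$.

Suppose this is always zero. Conjugate cyclically reduced words of length at least two differ by a cyclic permutation followed by conjugation by an element of $C$ [MKS, Theorem 4.6]. So for every $n$ and $\gamma\in C$ there are $c\in C$ and a splitting $(ab)^n=pq$, with $p=(ab)^ia$ and $0\le i<n$, such that
\begin{equation}
\gamma pq=c\,p\gamma q\,c^{-1}.\tag{3.3}
\end{equation}

Suppose first that $M$ is a Sol manifold. Then both sides of $T$ are twisted $I$-bundles and $C$ is normal. The elements $a,b$ act on $C$ with determinant $-1$, and $ab$ acts by an Anosov matrix. Choose an odd prime $r$ modulo which this matrix is diagonalizable, and take $n=r-1$. Then $pq$ acts trivially on $C/rC$, and 3.3 says that $p$ fixes $\gamma$ in $C/rC$. Each of the $r-1$ possible elements $p$ has determinant $-1$, so it fixes at most a line. But $C/rC$ has $r+1$ lines, a contradiction.

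Otherwise the splitting given by the torus decomposition is acylindrical ([WZ, Lemma 2.4]; see [CeS] for manifolds with boundary). So for large $n$ we have $C\cap gCg^{-1}=1$ for every reduced word $g$ of length at least $n$. Fix such an $n$. By 3.3 and the normal form theorem,
\[p^{-1}(c^{-1}\gamma)p=\gamma\,qc^{-1}q^{-1}\in C.\]
If $p$ has length at least $n$, then $c=\gamma$ and $q$ commutes with $\gamma$. If $q$ has length at least $n$, then $c=1$ and $p$ commutes with $\gamma$. Since $C$ is not a finite union of cyclic groups, some reduced word $g$ of odd length centralizes a subgroup $C'$ of finite index in $C$.

In the cover $M'$ with group $C'$, the torus $T$ has a compact lift $T'$, and $g$ acts as a deck transformation. Now $M'$ is aspherical and $g$ acts trivially on its fundamental group. Hence $[gT']=[T']\ne0$ in $H_2(M')$. The disjoint tori $T'$ and $gT'$ both separate $M'$. Since they are not null-homologous, each side of each of them is non-compact or meets the boundary. So there is a proper line, ray or arc which crosses each of them once. But all lifts of $T$ are co-oriented from the $G_1$ side to the $G_2$ side, and $g$ has odd length. Thus the two crossings have opposite signs, contradicting $[gT']=[T']$.
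\end{proof}

This completes the proof of Theorem 1.5, up to Lemma 2.4.

\section{Final remarks and problems}

\begin{remark}\textbf{4.1.} Problem 4.6 of [PT] asks whether the construction extends to closed 3-manifolds by means of projections to a Heegaard surface. Theorem 1.5 tells for which manifolds its conclusion, in the form 1.3, is true. It does not provide a proof by projections.
\end{remark}

\begin{remark}\textbf{4.2.} Theorem A of [KL], on power series invariants, is stated also for Seifert fibred rational homology spheres. Case 3 above shows that when the fundamental group is infinite the initial values cannot be arbitrary, even to first order. We have not used that statement.
\end{remark}

The torsion found in \S3 disappears when $h$ is inverted. So one case of Przytycki's conjecture, which is formulated over $\Z[v^{\pm1},z^{\pm1}]$, is not decided here, although its analogue over $R$ is false.

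\begin{problem}\textbf{4.3.} Let $M$ be a non-Haken Seifert fibred manifold with infinite fundamental group. Is its HOMFLYPT skein module free over $\Z[v^{\pm1},z^{\pm1}]$?
\end{problem}

\begin{problem}\textbf{4.4.} Does Theorem 1.5 hold for the quasi Conway algebras of [PT, \S3]? Does it have an analogue for the Kauffman polynomial?
\end{problem}

Several of the ideas used above have precedents. Step 2 imitates Birkhoff's curve shortening. Morse theory on loop spaces is combined with the HOMFLYPT relation, for Hecke algebras, by Honda, Krutowski, Tian and Yuan [HKTY]. Sikora [S] showed that in $S^3$ Conway algebras distinguish no more than the HOMFLYPT polynomial, and our passage to Conway algebras is in the spirit of his result and of the Murdoch--Toyoda theorem. The commutativity of $D$ is an identity of Traczyk and Bowszyc (see [P2]). Non-vanishing results related to Proposition 3.2 were obtained by Abbaspour [A] for the loop product and by Chas and Gadgil [CG] for orbifolds. Torsion caused by a non-separating sphere is noted in [P3].

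\section{Appendix}

We now prove Lemma 2.4. We may assume that $\theta$ is irrational. We use the classical fact [HK, T] that a closed braid is a combination of braids consisting of torus knots $(d_i,1)$ placed side by side, and equally of torus knots $(d_i,-1)$. It holds over $R$, since it follows by conjugation from the decomposition $H_d=H_{d-1}+H_{d-1}\sigma_{d-1}^{\pm1}H_{d-1}$ of the Hecke algebra.

We use induction on $k$, the case $k=1$ being clear. Call a closed braid with $k$ strands \emph{bad} if it is not in the span of the $K_\J$, and suppose that bad braids exist. Let $\omega^2$ be the infimum of $E/N$ over them. By Fourier expansion, $\omega\ge\min_{J\le k}\omega_J>0$. Put $Q=E-\omega^2N$. Then $Q\ge0$ on bad braids.

For $\omega|t-t_0|<\pi/2$ introduce the coordinates $(\tau,\eta)$ by
\[\xi=e^{2\pi i\theta t}\cos(\omega(t-t_0))\,\eta,\qquad \tau=\omega^{-1}\tan(\omega(t-t_0)).\]
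The part of $Q$ over an interval becomes $\sum\int|d\eta/d\tau|^2d\tau$, plus terms which depend only on the set of end points. So the extremals of $Q$ become straight lines. After the substitution $\eta\mapsto\varepsilon\eta$, the Euclidean length of a braid is
\[\text{const}+\tfrac12\varepsilon^2\sum\int|d\eta/d\tau|^2d\tau+O(\varepsilon^4).\]
This substitution preserves the expansion of Lemma 2.1. Hence, by 2.1(ii), straightening a braid in a cylinder in these coordinates does not increase $Q$.

Take bad braids with $N=1$ and $Q\to0$. Divide $\R/\Z$ by nodes into intervals shorter than $\pi/\omega$. The values of the strands at the nodes are bounded, since $E$ and $N$ are. They do not all tend to zero, because Wirtinger's inequality gives
\[Q\ge c_0N-c_1\sum|\xi(\text{node})|^2\]
with constants $c_0,c_1>0$. Straighten over each interval and keep bad terms. A subsequence converges to a non-zero family of broken extremals with $Q=0$.

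We remove its corners as in Step 3. About each of its points over a node take a small cylinder which it meets only in segments joining that point to the bottom and to the top. Straighten there and keep bad terms. In the limit, the integral $\int|d\eta/d\tau|^2d\tau$ along a chord is at most that along the corresponding two segments, with equality only if they coincide. Since $Q\ge0$ on bad braids, equality holds for all chords.

We obtain bad braids converging to a non-zero family of smooth closed extremals. Each of these is a combination of functions $e_s$ with $s$ rational and $2\pi|s-\theta|=\omega$. As $\theta$ is irrational, there is only one such $s$; let $j$ be its denominator. So the limit consists of covers of disjoint curves $ce_s$, $c\neq0$, and of the core of $W$ taken $k_0<k$ times. A bad braid close to it is a union of closed braids in disjoint tubes about these curves.

Expand the braid about the core by the inductive hypothesis. Expand the others by the classical fact, using the framing given by the neighbouring curves $ce_s$ and the sign $\pm$ of $\theta-s$. Some term is bad. It consists of a braid $\varepsilon_0K_{\J'}$, possibly empty, and of components
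\[c_i\big(e_s+\varepsilon_ie_{s\pm1/J_i}\big),\qquad j\mid J_i,\quad c_1>c_2>\dots>0.\]
Its isotopy class is the same for all sufficiently small positive $\varepsilon_0,\varepsilon_i$. The terms $c_ie_s$ contribute nothing to $Q$.

Suppose $s\ne s_{J_i}$ for some $i$. Then $s\pm1/J_i$ is nearer to $\theta$ than $s$, so the $i$-th component has $Q<0$. Taking the other $\varepsilon$'s much smaller than $\varepsilon_i$, we get a bad braid with $Q<0$, which is impossible. Hence the $i$-th component is $c_iK_{J_i}$, and $\omega_{J_i}=\omega$.

In the same way the outermost part $J$ of $\J'$ has $\omega_J\ge\omega$. Otherwise its component has $Q<0$, and we can make all the other contributions negligible.

Thus our bad braid is one of the $K_\J$. This contradiction proves Lemma 2.4. \qed

\end{document}
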